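\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\sech}{sech}
\newcommand{\og}{\overline{g}}
\newcommand{\oP}{\overline{P}}
\newcommand{\onabla}{\overline{\nabla}}
\newcommand{\odelta}{\overline{\delta}}
\newcommand{\oG}{\overline{\Gamma}}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\hF}{\widehat{\mathcal{F}}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp Sobolev trace inequalities for the $\sigma_k$-curvature}
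\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp Sobolev trace and Lebedev--Milin inequalities for the
$\sigma_k$-curvature conjectured by Case and Wang, for every $k\geq2$, and
show that the extremal metrics are the flat ones. Above the critical order we
prove a sharp reverse inequality. The main tool is a symmetrization theorem
for the total $\sigma_k$-curvature on the closed sphere.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $(X,g_0)$ be the closed round hemisphere $S_+^{n+1}$, $n\geq2$, with
boundary $M=S^n$. Given a metric $g=e^{2u}g_0$, write $\og$ for the induced
metric on $M$ and $H$ for the mean curvature of $M$. The
\emph{$\sigma_k$-curvature} of Viaclovsky~\cite{Viaclovsky} is the $k$-th
elementary symmetric function of the Schouten tensor $P$.
S.~Chen~\cite{Chen09} found a boundary invariant $H_k$, with $H_1=H$, such
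that the conformal gradient of
\[ \mS_k(g):=\int_X\sigma_k^g\,\dvol_g+\oint_M H_k^g\,\dvol_{\og} \]
is $n+1-2k$ times the pair $(\sigma_k,H_k)$. When $n+1=2k$, Case and
Wang~\cite{CW18} replace $\mS_k$ by
\[ \mF_k(g):=\int_0^1\left\{\int_X v\,\sigma_k^{g_s}\,\dvol_{g_s}
   +\oint_M v\,H_k^{g_s}\,\dvol_{\og_s}\right\}ds . \]
Here $g=e^{2v}g_\flat$ and $g_s=e^{2sv}g_\flat$, and $g_\flat$ is the metric
of the Euclidean unit ball, transferred to $X$ by stereographic projection.

The sharp trace inequality of Escobar~\cite{Escobar} and
Beckner~\cite{Beckner} says that flat metrics minimize $\mS_1$ when the
volume of the boundary is fixed. Case and Wang~\cite[(1.7)]{CW18} conjectured
that the same is true of $\mS_k$, $2k<n+1$, among metrics in the closure of
the positive $k$-cone. They later conjectured it for metrics with
$\sigma_j\geq0$ and $H_j>0$ for $1\leq j\leq k-1$, together with an analogue
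in the critical dimension~\cite[Conjectures~1.1 and~1.2]{CW20}. Our main
result proves all three conjectures.

\begin{thm}\label{thm:main}
Let $n\geq2$ and $2\leq k\leq n+1$. Let $g=e^{2u}g_0$, $u\in C^2(X)$, satisfy
one of the following conditions:
\begin{enumerate}
\item[(A)] $\sigma_j^g\geq0$ in $X$ for $1\leq j\leq k$;
\item[(B)] $\sigma_j^g\geq0$ in $X$ for $1\leq j\leq k-1$, and $H^g\geq0$ on
$M$.
\end{enumerate}
Set $\omega_n=\Vol_{\og_0}(M)$, $V=\Vol_{\og}(M)/\omega_n$ and
$c_{n,k}=\frac{n!}{(n+1-k)!(2k-1)!!}$. Then
\begin{align}
\label{eqn:sub} \mS_k(g)&\geq c_{n,k}\,\omega_nV^{\frac{n+1-2k}{n}},
  &&\text{if $2k<n+1$},\\
\label{eqn:crit} \mF_k(g)&\geq \frac{c_{n,k}\,\omega_n}{n}\log V,
  &&\text{if $2k=n+1$},\\
\label{eqn:super} \mS_k(g)&\leq c_{n,k}\,\omega_nV^{\frac{n+1-2k}{n}},
  &&\text{if $2k>n+1$}.
\end{align}
In each case, equality holds if and only if $g$ is flat.
\end{thm}

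Condition (A) places no restriction on the sign of $H$, and it holds
throughout the closure of the positive $k$-cone in the $C^{1,1}$-norm.
Condition (B) places no restriction on the sign of $\sigma_k$, and it is
weaker than the hypothesis in~\cite{CW20}. In~\eqref{eqn:crit} we have
$c_{n,k}=2^{(n+1)/2}/(n+1)$. This value is forced by scaling; the exponent
$(n+1)/n$ in the arXiv version of~\cite[Conjecture~1.2]{CW20} should read
$(n+1)/2$.

To our knowledge, none of these inequalities was previously known for any
$k\geq2$. Case and Wang proved a Dirichlet principle for
$\mS_k$~\cite{CW18}. For $k=2$, they also proved non-sharp inequalities and
classified local minimizers when $3\leq n\leq5$~\cite{CW20}. On the closed
sphere, the sharp inequalities are due to Guan and Wang~\cite{GuanWang} in
the positive $k$-cone, and to Ge, Wang and Wei~\cite{GWW} in the positive
$(k-1)$-cone.

Our treatment of equality uses the following Obata-type theorem.

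\begin{thm}\label{thm:obata}
Let $n\geq2$ and $2\leq k\leq n+1$. Suppose that $g=e^{2u}g_0$,
$u\in C^2(X)$, satisfies \textup{(A)}, that $\sigma_k^g\equiv0$, and that
$H_k^g$ is a positive constant. Then $g$ is flat.
\end{thm}

Case and Wang~\cite[Theorem~1.2]{CW18} obtained this conclusion under the
assumption $\sup H\leq(k+1)\inf H$. For smooth metrics, that assumption was
recently removed by X.~Chen and Wei~\cite{ChenWei} and, when $k=2$, by
Wu~\cite{Wu}. For $\sigma_k$ a positive constant, see Wei~\cite{Wei} and Chu,
Li and Li~\cite{CLL}. The equation $\sigma_k=0$ is degenerate, so extremals
are not known in advance to be smooth; we therefore give a different proof,
valid for $C^2$ metrics.

Classifying critical points does not prove Theorem~\ref{thm:main}, because it
does not produce a minimizer. We avoid this difficulty by solving equations
only on the closed sphere. Up to a small error, $2\mS_k(g)$ is the total
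$\sigma_k$-curvature of a smoothing of the double of $g$. We replace the
boundary volume by an integral against the weight
$(x_{n+2}^2+\eps^2)^{-1/2}$, which concentrates on the equator and has
exactly the monotonicity required by the method of moving spheres. An
energy-decreasing iteration then leads to a rotationally symmetric metric,
for which the inequality follows from the Dirichlet principle. The doubled
metric need not lie in the positive $k$-cone. Under either (A) or (B),
however, it fails to do so only by a tensor of rank one, and such a defect
can be removed at an arbitrarily small cost in energy.

This article is organized as follows. Section~\ref{sec:bg} collects the
algebraic and variational facts that we need. Section~\ref{sec:sym} proves
the symmetrization theorem. Section~\ref{sec:ineq} proves the inequalities of
Theorem~\ref{thm:main}. Section~\ref{sec:obata} proves
Theorem~\ref{thm:obata} and characterizes equality.

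\section{Background}\label{sec:bg}

Throughout, $N:=n+1\geq3$, $2\leq k\leq N$ and $\kappa:=N-2k$.

\subsection{Elementary symmetric functions}

For a symmetric matrix $A$, let $T_{j-1}(A)=\partial\sigma_j/\partial A$ be
the Newton tensor, and let $\Gamma_j^+=\{\sigma_1,\dotsc,\sigma_j>0\}$. We
use the following standard facts; see~\cite{CNS}.
\begin{enumerate}
\item[(G1)] $\Gamma_j^+$ is an open convex cone. Its closure is
$\oG_j=\{\sigma_1,\dotsc,\sigma_j\geq0\}$, and
$\Gamma_j^+=\oG_j\cap\{\sigma_j>0\}$. The function $\sigma_j^{1/j}$ is
concave, hence superadditive, on $\oG_j$. In particular, adding a nonnegative
matrix preserves both cones and does not decrease $\sigma_j$ on them.
\item[(G2)] For every $A$, every unit vector $\xi$ and every $s\in\bR$,
\[ \sigma_j(A+s\,\xi\otimes\xi)=\sigma_j(A)+sT_{j-1}(A)(\xi,\xi),\qquad
   T_{j-1}(A)(\xi,\xi)=\sigma_{j-1}(A|_{\xi^\perp}). \]
\item[(G3)] If $A\in\Gamma_j^+$, then $T_{j-1}(A)>0$ and
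$A|_{\xi^\perp}\in\Gamma_{j-1}^+$.
\end{enumerate}
For $a\in\bR$, let $A\oplus a$ be the block diagonal matrix with blocks $A$
and $a$. Then $\sigma_j(A\oplus a)=\sigma_j(A)+a\sigma_{j-1}(A)$.

\subsection{The energy functional}

Write $X=\{x\in S^N\subset\bR^{N+1}: x_{N+1}\geq0\}$. Let $\eta$ be the
outward unit normal, and use bars for objects on $M$. The Schouten tensor of
$g_u:=e^{2u}g_0$ is
\[ P_u=\tfrac12g_0-\nabla^2u+du\otimes du-\tfrac12|\nabla u|^2g_0 . \]
We take its eigenvalues with respect to $g_0$, so that
$\sigma_k^{g_u}=e^{-2ku}\sigma_k(P_u)$. On $M$, set
\[ h_u:=\eta_{g_0}u=e^uH^{g_u},\qquad Q_u:=P_u|_{TM},\qquad
   \oP_u:=Q_u+\tfrac12h_u^2\,\og_0 . \]
The tensor $\oP_u$ is given by the same formula as $P_u$, applied to $u|_M$
on $(M,\og_0)$. It is a Codazzi tensor for $\og_u$.

Since $M$ is umbilic, \cite[Lemma~5.2]{CW18} gives
\[ H_k=\sum_{j=0}^{k-1}\frac{(n-j)!}{(n+1-k)!(2k-2j-1)!!}
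   H^{2k-2j-1}\sigma_j(P|_{TM}). \]
Equivalently,
\begin{equation}\label{eqn:Hk}
 H_k=\int_0^H\sigma_{k-1}\bigl(P|_{TM}+\tfrac12(H^2-r^2)\og\bigr)\,dr .
\end{equation}
To see this, expand the integrand and use
$\int_0^H\bigl(\frac{H^2-r^2}{2}\bigr)^idr=\frac{i!}{(2i+1)!!}H^{2i+1}$.
Define also
\[ S:=\int_0^HT_{k-2}\bigl(P|_{TM}+\tfrac12(H^2-r^2)\og\bigr)\,dr . \]
If $P\in\oG_k$, then $P|_{TM}\in\oG_{k-1}$. In that case (G1)--(G3) show that
\begin{equation}\label{eqn:signs}
 \text{$H_k$ has the sign of $H$,}\qquad\text{and}\qquad
 S\geq c\,H^{2k-3}\,\og\ \text{ wherever $H\geq0$},
\end{equation}
for some $c=c(k)>0$.

For $u\in C^2(X)$ and $g=g_u$, define a signed measure and a symmetric form by
\begin{align*}
 \lp\mu(u),\phi\rp&:=\int_X\phi\,\sigma_k^g\,\dvol_g
    +\oint_M\phi\,H_k^g\,\dvol_{\og},\\
 \mD_u(\psi,\phi)&:=\int_XT_{k-1}^g(\nabla\psi,\nabla\phi)\,\dvol_g
    +\oint_MS^g(\onabla\psi,\onabla\phi)\,\dvol_{\og}.
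\end{align*}
With respect to $g_0$, the interior and boundary densities of $\mu(u)$ are
\begin{equation}\label{eqn:densities}
 e^{\kappa u}\sigma_k(P_u)\qquad\text{and}\qquad
 e^{\kappa u}\int_0^{h_u}\sigma_{k-1}\bigl(\oP_u-\tfrac12r^2\og_0\bigr)\,dr .
\end{equation}
The next lemma is the weak form of~\cite[Lemma~2.2]{CW18}.

\begin{lem}\label{lem:variation}
If $u,\psi\in C^2(X)$ and $\phi$ is Lipschitz, then
\[ \left.\frac{d}{dt}\right|_{t=0}\lp\mu(u+t\psi),\phi\rp
   =\mD_u(\psi,\phi)+\kappa\lp\mu(u),\psi\phi\rp . \]
\end{lem}

\begin{proof}
By approximation we may take $u$ and $\psi$ smooth. We compute with respect
to $g_u$, writing $\delta$ for the divergence. Since $T_{k-1}$ is
divergence-free, $\dot\sigma_k=-2k\psi\sigma_k-\delta(T_{k-1}(\nabla\psi))$.
By~\eqref{eqn:Hk},
\[ \dot H_k=-(2k-1)\psi H_k+\sigma_{k-1}(P|_{TM})\,\eta\psi
   -\lp S,\onabla^2\psi\rp . \]
For constant $r$, the tensor $T_{k-2}(\oP-\frac12r^2\og)$ is divergence-free,
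so $\odelta S=T_{k-2}(P|_{TM})(\onabla H)$. The Codazzi equation
$P(\eta,\cdot)|_{TM}=-dH$ gives
\[ T_{k-1}(\eta,\nabla\psi)=\sigma_{k-1}(P|_{TM})\,\eta\psi
   +T_{k-2}(P|_{TM})(\onabla H,\onabla\psi). \]
Hence
$\dot H_k=-(2k-1)\psi H_k+T_{k-1}(\eta,\nabla\psi)-\odelta(S(\onabla\psi))$.
Now integrate by parts.
\end{proof}

The flat unit ball corresponds to $u_\flat:=-\log(1+x_{N+1})$. It has
$P_{u_\flat}=0$, $u_\flat|_M=0$ and $H_k=c_{n,k}$. Define
\begin{equation}\label{eqn:F}
 \mF(u):=\mF(0)+\int_0^1\lp\mu(su),u\rp\,ds,
\end{equation}
with $\mF(0)$ chosen so that $\mF(u_\flat)=0$. Because $\mD_u$ is symmetric,
Lemma~\ref{lem:variation} shows that $d\mF_u=\mu(u)$. It follows that
$\mF(u)=\mF_k(g_u)$ if $\kappa=0$, and that
$\kappa\mF(u)=\mS_k(g_u)-c_{n,k}\omega_n$ in general. Set
\[ \ell(u):=\frac1n\log\Bigl(\frac1{\omega_n}\oint_Me^{nu}\dvol_{\og_0}\Bigr),
   \qquad
   \Theta(\alpha):=\mF(u_\flat+\alpha)
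   =c_{n,k}\,\omega_n\int_0^\alpha e^{\kappa r}dr . \]
The function $\Theta$ is strictly increasing, and
\eqref{eqn:sub}--\eqref{eqn:super} are the three cases of the single
inequality
\begin{equation}\label{eqn:main}
 \mF(u)\geq\Theta(\ell(u)).
\end{equation}

For $u\in C^2(S^N)$, let $u^\ast$ be its reflection across $M$, and set
$\hF(u):=\mF(u|_X)+\mF(u^\ast|_X)$. The boundary density
in~\eqref{eqn:densities} is odd in $h_u$, so the boundary terms cancel and
\[ d\hF_u=e^{\kappa u}\sigma_k(P_u)\,\dvol_{g_0}. \]
On $S^N$ we use $\mu$ and $\mD$ to denote the same objects without boundary
terms.

For a M\"obius transformation $\Phi$ of $X$, define $u^\Phi$ by
$g_{u^\Phi}=\Phi^\ast g_u$. Since $\mu$ is natural, $\mF(u^\Phi)-\mF(u)$ is
independent of $u$, and hence defines a homomorphism from the M\"obius group
to $\bR$. The group is generated by involutions, so $\mF(u^\Phi)=\mF(u)$.
Likewise, $\hF$ is invariant under the M\"obius group of $S^N$. The flat
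conformal metrics on $X$ correspond to the functions $(u_\flat+\alpha)^\Phi$,
so they give equality in~\eqref{eqn:main}.

We will use the following form of the convexity behind the Dirichlet
principle of~\cite{CW18}. Set
$\mQ_u(\psi,\phi):=\mD_u(\psi,\phi)+N\lp\mu(u),\psi\phi\rp$.

\begin{lem}\label{lem:path}
Let $u_0,u_1$ be $C^2$ functions on $X$. For $t\in[0,1]$, define $u_t$, $w$,
$\psi$ and $\vartheta$ by
\[ e^{-2ku_t}=(1-t)e^{-2ku_0}+te^{-2ku_1},\qquad
   w=\int_{u_0}^{u_1}e^{-2kr}dr, \]
$\psi=u_1-u_0$ and $\vartheta=te^{2k(u_t-u_1)}\in[0,1]$. Then
$\dot u_t=e^{2ku_t}w$, $h_{u_t}=(1-\vartheta)h_{u_0}+\vartheta h_{u_1}$, and
\begin{equation}\label{eqn:pathP}
 P_{u_t}\geq(1-\vartheta)P_{u_0}+\vartheta P_{u_1}
   +\tfrac12\vartheta(1-\vartheta)|\nabla\psi|^2g_0 .
\end{equation}
Moreover, for every Lipschitz function $\phi$,
\begin{align}
 \label{eqn:difference}
 \lp\mu(u_1),e^{2ku_1}\phi\rp-\lp\mu(u_0),e^{2ku_0}\phi\rp
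   &=\int_0^1\mQ_{u_t}(\dot u_t,e^{2ku_t}\phi)\,dt,\\
 \label{eqn:taylor}
 \mF(u_1)-\mF(u_0)-\lp\mu(u_0),e^{2ku_0}w\rp
   &=\int_0^1(1-t)\,\mQ_{u_t}(\dot u_t,\dot u_t)\,dt .
\end{align}
The same statements hold on $S^N$, with $\hF$ in place of $\mF$.
\end{lem}

\begin{proof}
We have $du_t=(1-\vartheta)du_0+\vartheta\,du_1$ and
$d\vartheta=-2k\vartheta(1-\vartheta)d\psi$. Hence the left side
of~\eqref{eqn:pathP} exceeds the right side by
$(2k-1)\vartheta(1-\vartheta)\,d\psi\otimes d\psi$. Since $\kappa+2k=N$,
Lemma~\ref{lem:variation} gives
$\frac{d}{dt}\lp\mu(u_t),e^{2ku_t}\phi\rp=\mQ_{u_t}(\dot u_t,e^{2ku_t}\phi)$.
This proves~\eqref{eqn:difference}. Taking $\phi=w$ gives
$\frac{d^2}{dt^2}\mF(u_t)=\mQ_{u_t}(\dot u_t,\dot u_t)$, which
proves~\eqref{eqn:taylor}.
\end{proof}

\begin{cor}\label{cor:radial}
Suppose that $v\in C^2(S^N)$ depends only on $s=x_{N+1}$ and that
$P_v\in\oG_k$. Then
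\[ \hF(v)\geq2\Theta\bigl(v(s)+\tfrac12\log(1-s^2)\bigr)
   \qquad\text{for all $s\in(-1,1)$}. \]
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:path} on $X$ with $u_0=u_\flat+v(0)$ and $u_1=v|_X$.
Then $w$ vanishes on $M$, so the boundary terms in~\eqref{eqn:taylor} vanish.
Also $\sigma_k(P_{u_0})=0$ and $P_{u_t}\in\oG_k$. Therefore
$\mF(v|_X)\geq\Theta(v(0))$, and the same holds for $v^\ast$. This is the
case $s=0$. For general $s$, apply this case to $v^\Phi$, where $\Phi$ is a
M\"obius transformation which commutes with $O(n+1)$ and maps $M$ onto
$\{x_{N+1}=s\}$.
\end{proof}

\section{Symmetrization on the sphere}\label{sec:sym}

The goal of this section is to prove~\eqref{eqn:main} for smooth metrics in
the positive $k$-cone of $S^N$, with $\hF/2$ in place of $\mF$. We begin with
the elliptic theory that we need.

Let $B\geq0$ be a smooth symmetric two-tensor on $S^N$ and let $a\geq0$ be a
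constant. Set
\[ K(v):=1+\max_{S^N}\bigl(|\nabla^2v|+|\nabla v|^2\bigr). \]
The following estimate uses the test function of S.~Chen~\cite{Chen05}.
Operators of the form $\sigma_k+a\sigma_{k-1}$ were studied by Guan and
Zhang~\cite{GuanZhang}.

\begin{lem}\label{lem:C2}
Let $v\in C^\infty(S^N)$ be such that $Z:=(P_v+B)\oplus a\in\Gamma_k^+$, and
set $f:=\sigma_k(Z)^{1/k}$. Then
\[ K(v)^2\leq C\bigl(K(v)+\|\Delta f\|_\infty
   +K(v)^{1/2}\|\nabla f\|_\infty\bigr), \]
where $C$ depends only on $N$, $k$ and upper bounds for $a$ and
$\|B\|_{C^2}$.
\end{lem}

\begin{proof}
Write $K=K(v)$ and $W:=-\Delta v+|\nabla v|^2$. Since $\sigma_1(Z)$ and
$\sigma_2(Z)$ are positive,
\[ |Z|\leq\sigma_1(Z)=\tfrac N2+\tr B+a+W-\tfrac N2|\nabla v|^2 . \]
It follows that $K\leq C(1+\max W)$. Since $N\geq3$, it also follows that
$|\nabla v|^2\leq C(1+|\nabla^2v|)$ pointwise. Thus
$K\leq C(1+|\nabla^2v|)$ at a maximum point of $W$.

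Let $F^{ij}$, $1\leq i,j\leq N$, be the derivatives of $\sigma_k^{1/k}$ at
$Z$, and let $\tau=\sum_iF^{ii}$. The matrix $(F^{ij})$ is positive. By
concavity and homogeneity, $\tau\geq\sigma_k(g_0\oplus0)^{1/k}\geq1$.
Differentiate the definition of $f$ once and twice, use concavity, and
commute derivatives. This gives
\begin{align*}
 \lp\nabla f,\nabla v\rp&=F^{ij}\bigl(-v_lv_{lij}+v_i(|\nabla v|^2)_j\bigr)
   -\tfrac\tau2v_l(|\nabla v|^2)_l+O(\tau K),\\
 \Delta f&\leq F^{ij}\bigl(-(\Delta v)_{ij}+2v_{il}v_{jl}
   +2v_i(\Delta v)_j\bigr)-\tau|\nabla^2v|^2-\tau v_l(\Delta v)_l+C\tau K .
\end{align*}
Since $W_{ij}=-(\Delta v)_{ij}+2v_{il}v_{jl}+2v_lv_{lij}$, we obtain
\[ F^{ij}W_{ij}\geq\tau|\nabla^2v|^2+2F^{ij}v_iW_j-\tau v_lW_l
   +\Delta f-2\lp\nabla f,\nabla v\rp-C\tau K . \]
Evaluate at a maximum point of $W$ and divide by $\tau$.
\end{proof}

\begin{lem}\label{lem:existence}
Let $L>0$, and let $f_s$, $s\in[0,1]$, be a smooth family of positive
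functions on $S^N$. Consider the problem
\begin{equation}\label{eqn:family}
 Z_s:=(P_v+sB)\oplus sa\in\Gamma_k^+,\qquad\sigma_k(Z_s)=f_se^{-Lv}.
\end{equation}
Every solution satisfies $|v|\leq C$, where $C$ depends only on $N$, $k$,
$L$, $a$, $\|B\|_\infty$ and $\|\log f_s\|_\infty$. A smooth solution for one
value of $s$ extends to a smooth family of solutions $v_s$, $s\in[0,1]$.
\end{lem}

\begin{proof}
At a maximum of $v$ we have $Z_s\geq\frac12g_0\oplus0$, and at a minimum we
have $Z_s\leq(\frac12g_0+B)\oplus a$. By (G1), this bounds $v$.
Lemma~\ref{lem:C2} then gives $K(v)^2\leq CK(v)$, so $Z_s$ stays in a compact
subset of $\Gamma_k^+$. The Evans--Krylov and Schauder
estimates~\cite[Chapters~6 and~17]{GT} bound all higher derivatives. The
linearized operator has the form
\begin{equation}\label{eqn:linearized}
 \phi\mapsto-T_{k-1}(Z_s)^{ij}\phi_{ij}+b^i\phi_i+Lf_se^{-Lv}\phi,
\end{equation}
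and is invertible by the maximum principle. The continuity method therefore
applies.
\end{proof}

Next we set up the method of moving spheres (cf.\ \cite{GNN,LiLi}). Fix
$e\in M$, and write $x=(\tanh r)e+(\sech r)\omega$, where $r\in\bR$ and
$\omega$ is a unit vector orthogonal to $e$. Then
$g_0=\sech^2r\,(dr^2+d\omega^2)$. The map
$R_\lambda(r,\omega):=(2\lambda-r,\omega)$ extends to a M\"obius involution
of $S^N$ which preserves $X$, and
\[ R_\lambda^\ast g_0=J^2g_0,\qquad x_{N+1}\circ R_\lambda=Jx_{N+1},\qquad
   J=\frac{\cosh r}{\cosh(2\lambda-r)} . \]
Let $D_\lambda:=\{x\cdot e>\tanh\lambda\}$. If $\lambda>0$, then $J>1$ in
$D_\lambda$. For a $C^1$ function $u$ on $S^N$ or on $X$, set
\[ u^\lambda:=u\circ R_\lambda+\log J,\qquad\psi_\lambda:=u^\lambda-u . \]
Then $\psi_\lambda=0$ on $\{r=\lambda\}$, and
\begin{equation}\label{eqn:start}
 \psi_\lambda\geq0\ \text{ in $D_\lambda$ for all sufficiently large
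 $\lambda$}.
\end{equation}
Indeed, $\psi_\lambda=U(r',\omega)-U(r,\omega)$, where $r'=2\lambda-r$ and
$U=u-\log\cosh r$. The function $U+|r|$ is bounded, and there is an $r_0>0$
such that $U$ is decreasing for $r\geq r_0$. The second fact
gives~\eqref{eqn:start} where $r'\geq r_0$. Where $r'<r_0$ we have
$r-|r'|\geq2(\lambda-r_0)$, so the first fact applies.

For $\eps>0$, let $\rho_\eps$ be the multiple of
$(x_{N+1}^2+\eps^2)^{-1/2}$ for which $\nu_\eps:=\rho_\eps\dvol_{g_0}$ is a
probability measure on $S^N$. We regard $\rho_\eps$ as a function of
$x_{N+1}$.

\begin{lem}\label{lem:moving}
Let $\Psi\in C^\infty(\bR)$ satisfy $\Psi'>0$ and $(\log\Psi')'\leq n$.
Suppose that $v\in C^2(S^N)$ satisfies $P_v\in\Gamma_k^+$ and
$e^{\kappa v}\sigma_k(P_v)=\gamma\rho_\eps\Psi'(v)$ for a constant
$\gamma>0$. Then $v$ depends only on $x_{N+1}$.
\end{lem}

\begin{proof}
Let $\lambda>0$ and write $s=x_{N+1}$. For $J>1$ we have
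$J\rho_\eps(Js)>\rho_\eps(s)$. Thus, in $D_\lambda$,
\[ e^{\kappa v^\lambda}\sigma_k(P_{v^\lambda})
   =\gamma J^N\rho_\eps(Js)\Psi'(v^\lambda-\log J)
   \geq\gamma J\rho_\eps(Js)\Psi'(v^\lambda)
   >\gamma\rho_\eps(s)\Psi'(v^\lambda). \]
By (G1) and (G3), $\psi_\lambda=v^\lambda-v$ is therefore a strict
supersolution in $D_\lambda$ of a linear, uniformly elliptic equation with
bounded coefficients. If $\psi_\lambda\geq0$ in $D_\lambda$, then the strong
maximum principle and the Hopf lemma give $\psi_\lambda>0$ in $D_\lambda$ and
$\partial_r\psi_\lambda>0$ on $\partial D_\lambda$. Hence the closed set of
those $\lambda\in(0,\infty)$ for which $\psi_\lambda\geq0$ in $D_\lambda$ is
also open. It is nonempty by~\eqref{eqn:start}. Letting $\lambda\to0$ gives
$v\circ R_0\geq v$ in $D_0$. Replacing $e$ by $-e$ shows that $v$ is
invariant under reflection in $e^\perp$. These reflections generate $O(n+1)$.
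\end{proof}

We now prove the symmetrization theorem. The iteration below is in the spirit
of the Ricci iteration~\cite{Rubinstein}, and the nonlinearity is truncated
as in the variational theory of Hessian equations~\cite{ChouWang}. We never
need to remove the truncation.

\begin{thm}\label{thm:sym}
Let $\eps>0$, and let $u\in C^\infty(S^N)$ satisfy $P_u\in\Gamma_k^+$. Then
there is a $v\in C^2(S^N)$, depending only on $x_{N+1}$, such that
$P_v\in\Gamma_k^+$ and
\[ \hF(v)\leq\hF(u),\qquad
   \int_{S^N}e^{nv}d\nu_\eps\geq\int_{S^N}e^{nu}d\nu_\eps . \]
\end{thm}

\begin{proof}
Let $I=[\min u,\max u]$. Choose a smooth function $\Psi$ such that
$\Psi(r)=e^{nr}/n$ near $I$,
\[ \Psi'>0,\qquad-2k\leq(\log\Psi')'\leq n, \]
and $(\log\Psi')'=-2k$ outside a compact set. Then $\Psi'(r)\leq e^{nr}$ to
the right of $I$, and $\Psi'(r)\geq e^{nr}$ to the left of $I$. Hence
$\Psi(r)\leq e^{nr}/n$ on $\bR$. The function $\Lambda(r):=e^{2kr}\Psi'(r)$
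is nondecreasing, and is a positive constant near each of $\pm\infty$. Set
$\mG(v):=\int\Psi(v)\,d\nu_\eps$, and choose $r_\ast\in I$ with
$\mG(u)=\Psi(r_\ast)$.

Define a sequence $u_j$ by $u_0=u$ and the following rule. Given $u_j$, solve
\begin{equation}\label{eqn:step}
 \sigma_k(P_{v_j})=\rho_\eps\Lambda(u_j)e^{-Nv_j},\qquad
 P_{v_j}\in\Gamma_k^+ .
\end{equation}
This is possible by Lemma~\ref{lem:existence} with $B=0$ and $a=0$, starting
from the solution $0$ for the constant $f_0=\sigma_k(g_0/2)$. Then let
$u_{j+1}=v_j+c_j$, where $c_j$ is the unique constant for which
$\mG(u_{j+1})=\mG(u)$.

We first bound this sequence; all constants are independent of $j$. Since
$\log(\rho_\eps\Lambda)$ is bounded, $|v_j|\leq C$. Since $u_{j+1}$ takes the
value $r_\ast$, also $|c_j|\leq C$. Lemma~\ref{lem:C2} applied
to~\eqref{eqn:step} gives
\[ K(u_{j+1})^2\leq C\bigl(K(u_{j+1})+K(u_j)\bigr), \]
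so $K(u_j)$ is bounded. The tensors $P_{u_j}$ therefore lie in a compact
subset of $\Gamma_k^+$, and the right side of~\eqref{eqn:step} is bounded in
$C^2$. By the Evans--Krylov theorem, $u_j$ is bounded in $C^{2,\alpha}$ for
some $\alpha>0$.

Next apply~\eqref{eqn:taylor} to the path from $u_{j+1}$ to $u_j$, so that
$w=\int_{u_{j+1}}^{u_j}e^{-2kr}dr$. By~\eqref{eqn:step} and the monotonicity
of $\Lambda$,
\[ \lp\mu(u_{j+1}),e^{2ku_{j+1}}w\rp
   =e^{Nc_j}\int\Lambda(u_j)\,w\,d\nu_\eps
   \geq e^{Nc_j}\bigl(\mG(u_j)-\mG(u_{j+1})\bigr)=0 . \]
By~\eqref{eqn:pathP} and (G1), the Schouten tensor lies in $\Gamma_k^+$ along
this path, and $\sigma_k$ is uniformly positive. Hence
\[ \hF(u_j)-\hF(u_{j+1})\geq c\int_{S^N}(u_j-u_{j+1})^2\dvol_{g_0} \]
with $c>0$. As $\hF(u_j)$ is bounded, $u_{j+1}-u_j\to0$ in $L^2$. Along a
subsequence, $c_j\to c_\infty$, and both $u_j$ and $u_{j+1}$ converge in
$C^2$ to a function $v$. This function satisfies
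\[ P_v\in\Gamma_k^+,\qquad
   e^{\kappa v}\sigma_k(P_v)=e^{Nc_\infty}\rho_\eps\Psi'(v),\qquad
   \hF(v)\leq\hF(u). \]
By Lemma~\ref{lem:moving}, $v$ depends only on $x_{N+1}$. Finally,
\[ \int e^{nv}d\nu_\eps\geq n\mG(v)=n\mG(u)=\int e^{nu}d\nu_\eps .\qedhere \]
\end{proof}

\begin{cor}\label{cor:closed}
If $u\in C^\infty(S^N)$ and $P_u\in\Gamma_k^+$, then
$\hF(u)\geq2\Theta(\ell(u))$.
\end{cor}

\begin{proof}
Otherwise there is an $\alpha<\ell(u)$ with $\hF(u)<2\Theta(\alpha)$. Let $v$
be given by Theorem~\ref{thm:sym}. Corollary~\ref{cor:radial} implies that
$e^{nv}\leq e^{n\alpha}(1-x_{N+1}^2)^{-n/2}$. Therefore
\[ \int e^{nu}d\nu_\eps\leq e^{n\alpha}\int(1-x_{N+1}^2)^{-n/2}d\nu_\eps
   \qquad\text{for all $\eps>0$}. \]
Since $|s|^{-1}$ is not integrable at $s=0$, the weight $\rho_\eps$ tends to
zero uniformly away from $M$ as $\eps\to0$, and $\nu_\eps$ converges weakly
to the normalized measure on $M$. The function $(1-x_{N+1}^2)^{-n/2}$ equals
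$1$ on $M$, and is integrable on $S^N$ because $n<N$. In the limit we obtain
$e^{n\ell(u)}\leq e^{n\alpha}$, a contradiction.
\end{proof}

\section{The inequality}\label{sec:ineq}

Call $u\in C^\infty(S^N)$ \emph{admissible up to rank one} if there are a
smooth symmetric two-tensor $B\geq0$ and a constant $a\geq0$ such that, at
every point, $B\oplus a$ has rank at most one and
$(P_u+B)\oplus a\in\Gamma_k^+$. We first extend Corollary~\ref{cor:closed} to
such functions.

\begin{prop}\label{prop:rankone}
If $u$ is admissible up to rank one, then $\hF(u)\geq2\Theta(\ell(u))$.
\end{prop}

\begin{proof}
Let $f:=\sigma_k((P_u+B)\oplus a)$ and $L>|\kappa|$. Take $f_s=fe^{Lu}$
in~\eqref{eqn:family}, so that $u$ is a solution for $s=1$. Let $v_s$ be the
family of solutions with $v_1=u$. Differentiating in $s$ shows that the
operator~\eqref{eqn:linearized} sends $\dot v_s$ to
$-\lp T_{k-1}(Z_s),B\oplus a\rp\leq0$. By the maximum principle,
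$\dot v_s\leq0$. In particular, $v_0\geq u$.

Since $B\oplus a$ has rank at most one, (G2) and (G3) give
\[ \sigma_k(P_{v_s})=\sigma_k\bigl(Z_s-s(B\oplus a)\bigr)
   \leq\sigma_k(Z_s)=fe^{-L(v_s-u)} . \]
Therefore
\begin{align*}
 \hF(v_0)-\hF(u)
 &=\int_0^1\!\int_{S^N}e^{\kappa v_s}\sigma_k(P_{v_s})(-\dot v_s)
    \dvol_{g_0}\,ds\\
 &\leq\int_{S^N}f\int_u^\infty e^{\kappa r-L(r-u)}\,dr\,\dvol_{g_0}
  =\frac1{L-\kappa}\int_{S^N}fe^{\kappa u}\dvol_{g_0}.
\end{align*}
As $P_{v_0}\in\Gamma_k^+$, Corollary~\ref{cor:closed} gives
$\hF(v_0)\geq2\Theta(\ell(v_0))\geq2\Theta(\ell(u))$. Now let $L\to\infty$.
\end{proof}

To pass from the hemisphere to the sphere, we use coordinates
$(y,z)\in(-\frac\pi2,\frac\pi2)\times M$ in which
$g_0=dy^2+\cos^2y\,\og_0$ and $X=\{y\geq0\}$. Then
$h_u=-\partial_yu|_{y=0}$.

\begin{lem}\label{lem:double}
Let $u\in C^\infty(X)$. Suppose that either \textup{(a)} $P_u\in\Gamma_k^+$,
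or \textup{(b)} $P_u\in\Gamma_{k-1}^+$ and $h_u>0$. Then there are functions
$u_\delta\in C^\infty(S^N)$, admissible up to rank one, such that
$\hF(u_\delta)\to2\mF(u)$ and $\ell(u_\delta)\to\ell(u)$ as $\delta\to0$.
\end{lem}

\begin{proof}
Fix a smooth even function $\zeta$ with $\zeta(r)=|r|$ for $|r|\geq1$ and
$\zeta''>0$ on $(-1,1)$. Set $u_\delta(y,z):=u(\delta\zeta(y/\delta),z)$.
This is the even extension of $u$ outside the layer $|y|\leq\delta$, and
clearly $\ell(u_\delta)\to\ell(u)$. Write $h=h_u$ and $r=y/\delta$. In the
layer, Taylor expansion gives
\begin{equation}\label{eqn:layer}
 P_{u_\delta}=\Pi(r,z)+\delta^{-1}h\,\zeta''(r)\,dy\otimes dy+O(\delta).
\end{equation}
Here $\Pi$ is continuous on $[-1,1]\times M$ and independent of $\delta$, the
matrices $\Pi(\pm1,z)$ have the same eigenvalues as $P_u(0,z)$, and
\[ \Pi|_{TM}=\oP_u-\tfrac12h^2\zeta'(r)^2\og_0\geq Q_u . \]

In case (a), $Q_u\in\Gamma_{k-1}^+$. For small $\delta$, the restriction of
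$P_{u_\delta}$ to $\partial_y^\perp$ therefore lies in $\Gamma_{k-1}^+$
throughout the layer. By (G2), we may take $a=0$ and
$B=b\chi(y)\,dy\otimes dy$, where $\chi\geq0$ is a cutoff function equal to
one on the layer and $b$ is a large constant.

In case (b), we claim that $P_{u_\delta}\in\Gamma_{k-1}^+$ for small
$\delta$. For $r$ in a fixed small neighborhood of $\pm1$, we have
$\Pi\in\Gamma_{k-1}^+$, and the second term in~\eqref{eqn:layer} is
nonnegative. For the remaining values of $r$, the function $h\zeta''$ is
uniformly positive and $\Pi|_{TM}\in\Gamma_{k-2}^+$. By (G2),
\[ \sigma_j(P_{u_\delta})=\delta^{-1}h\zeta''\sigma_{j-1}(\Pi|_{TM})+O(1)>0
   \qquad\text{for $1\leq j\leq k-1$}. \]
This proves the claim. We may thus take $B=0$ and $a$ large.

It remains to compute the energy. Applying~\eqref{eqn:layer} and (G2) to
$su$, we find that, in the layer and uniformly in $s\in[0,1]$,
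\[ \sigma_k(P_{su_\delta})=\delta^{-1}sh\zeta''\,
   \sigma_{k-1}\bigl(\oP_{su}-\tfrac12(sh\zeta')^2\og_0\bigr)+O(1). \]
The integral of this expression over $|y|\leq\delta$ tends to
$\int_{-sh}^{sh}\sigma_{k-1}(\oP_{su}-\frac12q^2\og_0)\,dq$.
By~\eqref{eqn:densities}, $\lp\mu(su_\delta),u_\delta\rp\to2\lp\mu(su),u\rp$
uniformly in $s$. Since $\hF(0)=2\mF(0)$, the conclusion follows
from~\eqref{eqn:F}.
\end{proof}

\begin{thm}\label{thm:ineq}
If $u\in C^2(X)$ and $g_u$ satisfies \textup{(A)} or \textup{(B)}, then
$\mF(u)\geq\Theta(\ell(u))$.
\end{thm}

\begin{proof}
If $u$ satisfies the hypotheses of Lemma~\ref{lem:double}, this follows from
that lemma and Proposition~\ref{prop:rankone}. In general, let $u_t$ be the
path of Lemma~\ref{lem:path} from $u$ to $u_1=-\log(1+\frac12x_{N+1})$. The
function $u_1$ defines a spherical cap, with $P_{u_1}>0$ and $h_{u_1}>0$. For
$t>0$, the function $u_t$ therefore satisfies the open condition (a) or (b),
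respectively, and so do smooth functions close to it in $C^2$. Both sides of
the inequality are continuous on $C^2(X)$, so we may let $t\to0$.
\end{proof}

\section{An Obata theorem and the case of equality}\label{sec:obata}

We prove Theorem~\ref{thm:obata} by moving spheres. The interior equation is
degenerate, so we use the ellipticity of the boundary equation, which was
observed by Wei~\cite{Wei}. The strong maximum principle is replaced by a
logarithmic estimate (cf.\ \cite{BrezisPonce}) and a maximum principle for
sets of small measure (cf.\ \cite{BN}).

\begin{proof}[Proof of Theorem~\ref{thm:obata}]
Let $H_k=\gamma>0$. By~\eqref{eqn:signs}, $H>0$. By Hersch's
lemma~\cite{Hersch}, after a M\"obius transformation of $X$ we may assume that
\begin{equation}\label{eqn:balanced}
 \oint_Mx\,\dvol_{\og_u}=0 .
\end{equation}

\emph{Step 1: A comparison principle.} Let $u_0,u_1\in C^2(X)$ satisfy
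$P_{u_i}\in\oG_k$ and $\sigma_k(P_{u_i})=0$, and use the notation of
Lemma~\ref{lem:path}. Note that $w$ and $\psi$ have the same sign. Let $D$ be
an open subset of $X$ such that $\psi\geq0$ on its relative boundary and on
$D\cap M$. We claim that $\psi\geq0$ in $D$.

Let $\phi:=\min(w,0)\mathbf{1}_D$ and $\phi_t:=e^{2ku_t}\phi$. These functions
are Lipschitz and vanish on $M$, and $\phi_t=\dot u_t$ where $\phi\neq0$.
By~\eqref{eqn:difference}, $\int_0^1\mQ_{u_t}(\phi_t,\phi_t)\,dt=0$. As
$P_{u_t}\in\oG_k$, it follows that $\sigma_k(P_{u_t})=0$ where $\phi\neq0$.
On the other hand, \eqref{eqn:pathP} and (G1) give
$\sigma_k(P_{u_t})^{1/k}\geq\frac12\vartheta(1-\vartheta)|\nabla\psi|^2$.
Thus $\min(\psi,0)\mathbf{1}_D$ is constant, and hence zero.

\emph{Step 2: Positivity on the boundary.} Fix $e\in M$. Take $u_0=u$ and
$u_1=u^\lambda$, and write $w_\lambda$ for $w$. Both functions solve the same
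boundary value problem, so~\eqref{eqn:difference} becomes
\begin{equation}\label{eqn:weak}
 \gamma\oint_M\bigl(e^{(n+2k)u^\lambda}-e^{(n+2k)u}\bigr)\phi\,\dvol_{\og_0}
 =\int_0^1\mQ_{u_t}\bigl(e^{2ku_t}w_\lambda,e^{2ku_t}\phi\bigr)\,dt .
\end{equation}
Along this path, $T_{k-1}\geq0$, $\mu(u_t)\geq0$, and $S$ is uniformly
positive by~\eqref{eqn:signs}. All coefficients are bounded, and these bounds
are locally uniform in $\lambda$. Let
\[ M_\lambda:=D_\lambda\cap M,\qquad
   \mathcal{I}:=\{\lambda>0:w_\lambda\geq0\text{ on }M_\lambda\}. \]
The set $\mathcal{I}$ is closed in $(0,\infty)$, and is nonempty
by~\eqref{eqn:start}. Let $\lambda\in\mathcal{I}$. We claim that
$w_\lambda>0$ almost everywhere on $M_\lambda$.

First, $w_\lambda\not\equiv0$ on $M_\lambda$. Otherwise $\og_u$ would be
invariant under $R_\lambda$, and then
\[ \oint_Mx\cdot e\,\dvol_{\og_u}
   =\int_{M_\lambda}\bigl(\tanh r+\tanh(2\lambda-r)\bigr)\dvol_{\og_u}>0, \]
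contrary to~\eqref{eqn:balanced}. Second, $w_\lambda\geq0$ in
$D_\lambda\cap X$ by Step~1. Take $\phi=\chi^2/(w_\lambda+\eps)$
in~\eqref{eqn:weak}, where $\chi\in C_c^\infty(D_\lambda)$. The left side is
nonnegative, and $w_\lambda\phi\leq\chi^2$. Writing
$Y=\chi\nabla\log(w_\lambda+\eps)$, the interior gradient term on the right
is a bounded positive multiple of
\[ T_{k-1}(Y+Y_1,-Y+Y_2)\leq-\tfrac12T_{k-1}(Y,Y)+C, \]
where $Y_1$ and $Y_2$ are bounded independently of $\eps$. The boundary
gradient term has the same form, with $S$ in place of $T_{k-1}$. Therefore
\[ \oint_M\chi^2\,|\onabla\log(w_\lambda+\eps)|^2\dvol_{\og_0}\leq C \]
independently of $\eps\in(0,1)$. The cap $M_\lambda$ is connected, and
$w_\lambda$ is positive on an open subset of it. By the Poincar\'e
inequality, $\log(w_\lambda+\eps)$ is bounded in
$L^2_{\mathrm{loc}}(M_\lambda)$. Letting $\eps\to0$ proves the claim.

\emph{Step 3: $\mathcal{I}$ is open.} Let $\lambda\in\mathcal{I}$. By Step~2,
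the measure $m$ of $\{w_{\lambda'}<0\}\cap M_{\lambda'}$ tends to zero as
$\lambda'\to\lambda$. Apply~\eqref{eqn:weak} at $\lambda'$ with
$\phi=\min(w_{\lambda'},0)\mathbf{1}_{D_{\lambda'}}$. The left side is at
most $C\|\phi\|_{L^2(M)}^2$. The right side is
$\int_0^1\mQ_{u_t}(\phi_t,\phi_t)\,dt$, where $\phi_t=e^{2ku_t}\phi$.
Discarding the interior terms and using the Sobolev and H\"older inequalities
on $M$, we obtain
\[ \|\phi\|_{W^{1,2}(M)}^2\leq C\|\phi\|_{L^2(M)}^2
   \leq Cm^{2/n}\|\phi\|_{W^{1,2}(M)}^2 . \]
Hence $\phi=0$ on $M$ when $\lambda'$ is close to $\lambda$.

We conclude that $\mathcal{I}=(0,\infty)$ for every $e\in M$. As in
Lemma~\ref{lem:moving}, $u|_M$ is invariant under $O(n+1)$, so it equals a
constant $\alpha$. Applying Step~1 with $D=X$ to $u$ and $u_\flat+\alpha$, in
both orders, gives $u=u_\flat+\alpha$.
\end{proof}

It remains to show that extremals satisfy the Euler--Lagrange equation. This
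requires an argument because the constraints are active: a flat metric lies
at the vertex of the cone. One-sided variations will suffice.

\begin{prop}\label{prop:EL}
Let $u\in C^2(X)$. Suppose that $g_u$ satisfies \textup{(A)} or \textup{(B)}
and that $\mF(u)=\Theta(\ell(u))$. Then $\sigma_k^{g_u}\equiv0$ and
$H_k^{g_u}$ is a positive constant.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:ineq}, $u$ minimizes
$\mathcal{E}:=\mF-\Theta\circ\ell$ among functions satisfying the same
condition, (A) or (B). With $g=g_u$ and
$\gamma:=\Theta'(\ell(u))/\Vol_{\og}(M)>0$, we have
\[ d\mathcal{E}_u(\psi)=\int_X\psi\,\sigma_k^g\,\dvol_g
   +\oint_M\psi\,(H_k^g-\gamma)\,\dvol_{\og}. \]
Adding a constant preserves both conditions, so $d\mathcal{E}_u(1)=0$. It
therefore suffices to prove that $\sigma_k^g\leq0$ and $H_k^g\leq\gamma$.

If $\sigma_k^g>0$ at an interior point, then $P_u\in\Gamma_k^+$ near that
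point. All small variations supported nearby are then allowed, which forces
$\sigma_k^g=0$ there. Thus $\sigma_k^g\leq0$.

Suppose that $H_k^g>\gamma$ at some $p\in M$. Then $h_u(p)>0$. Under (A) this
follows from~\eqref{eqn:signs}, and under (B) from~\eqref{eqn:Hk} and
$H\geq0$. Choose a smooth function $\beta\colon M\to[0,1]$ with $\beta(p)=1$,
and small constants $c,y_0>0$, such that $H_k^g>\gamma$ on
$\operatorname{supp}\beta$ and $-\partial_yu\geq2c$ on
$[0,y_0]\times\operatorname{supp}\beta$. Let $0\leq\chi\leq1$ be a cutoff
function supported in $[0,y_0)$ and equal to one on $[0,y_0/2]$. For
$0<t\leq\tau\leq c$, set
\[ E:=e^{-\tau y/t},\qquad\psi:=-t\,\beta(z)^4\chi(y)E . \]
Below, $C$ is independent of $t$ and $\tau$, while $C_\tau$ is independent of
$t$. We claim that
\begin{equation}\label{eqn:monotone}
 P_{u+\psi}\geq P_u-C_\tau t^2g_0 .
\end{equation}
For $y\geq y_0/2$ this holds because $E$ is exponentially small in $1/t$. For
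$y\leq y_0/2$ we have $\psi_y=\tau\beta^4E$ and
$\psi_{yy}=-t^{-1}\tau^2\beta^4E$. The restriction of $P_{u+\psi}-P_u$ to
$\partial_y^\perp$ is
\[ \bigl(\tan y-u_y-\tfrac12\psi_y\bigr)\psi_y\,g_0+O(t\beta^2E). \]
Its mixed components are $O(\beta^3E)$, and its normal component is
$-\psi_{yy}+O(\beta^3E)$. Thus, for $Y\perp\partial_y$ and $\xi\in\bR$, its
value on the vector $Y+\xi\partial_y$ is at least
\begin{multline*}
 E\Bigl[(c\tau\beta^4-Ct\beta^2)|Y|^2-C\beta^3|Y||\xi|
   +\Bigl(\frac{\tau^2\beta^4}{t}-C\beta^3\Bigr)\xi^2\Bigr]\\
 \geq E\Bigl[(c\tau\beta^4-C_\tau t\beta^2)|Y|^2
   +\Bigl(\frac{\tau^2\beta^4}{2t}-C\beta^3\Bigr)\xi^2\Bigr].
\end{multline*}
Minimizing each coefficient over $\beta\geq0$ proves~\eqref{eqn:monotone}.
Note also that $h_{u+\psi}=h_u-\tau\beta^4$ is positive on
$\operatorname{supp}\beta$.

Let $\tilde u$ be the point at time $C_\tau't^2$ on the path of
Lemma~\ref{lem:path} from $u+\psi$ to $0$. Since $P_0=\frac12g_0$ and
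$h_0=0$, \eqref{eqn:pathP} and~\eqref{eqn:monotone} give
$P_{\tilde u}\geq(1-\vartheta)P_u$ if $C_\tau'$ is large and $t$ is small.
Hence $\tilde u$ satisfies the same condition, (A) or (B), as $u$.

Along this path, and along the segment $u+s\psi$, $s\in[0,1]$, the normal
component of the Schouten tensor is $O(1+t^{-1}\tau^2E)$ and the other
components are bounded. By (G2), $|\sigma_k|\leq C(1+t^{-1}\tau^2E)$. In
particular, $\mu$ has bounded total variation, so
$|\mathcal{E}(\tilde u)-\mathcal{E}(u+\psi)|\leq C_\tau t^2$. Moreover, the
interior part of $\lp\mu(u+s\psi),\psi\rp$ is bounded in absolute value by
\[ C\int_0^\infty(1+t^{-1}\tau^2E)\,tE\,dy\leq C\tau t+C_\tau t^2 . \]
By~\eqref{eqn:densities}, the boundary densities of $\mu(u+s\psi)$ and
$\mu(u)$ differ by at most $C\tau$. Altogether,
\[ 0\leq\mathcal{E}(\tilde u)-\mathcal{E}(u)
   \leq-t\oint_M\beta^4(H_k^g-\gamma)\,\dvol_{\og}+C\tau t+C_\tau t^2 . \]
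The integral is positive and independent of $t$ and $\tau$. Choosing first
$\tau$ and then $t$ small gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequalities \eqref{eqn:sub}--\eqref{eqn:super} are
Theorem~\ref{thm:ineq}, and we saw in Section~\ref{sec:bg} that flat metrics
give equality. Conversely, suppose that equality holds. By
Proposition~\ref{prop:EL}, $\sigma_k^g\equiv0$ and $H_k^g$ is a positive
constant. In particular, $g$ satisfies (A). By Theorem~\ref{thm:obata}, $g$
is flat.
\end{proof}

\end{document}
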